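\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\md}{md}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the integral curvature of $\CAT(\kappa)$ manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chowdhury, Hu, Romney and Tsou gave a complete proof that $\CAT(\kappa)$ surfaces have bounded integral curvature. We prove the corresponding theorem in every dimension, with curvature measured through volumes of balls in the sense of Kapovitch--Lytchak--Petrunin. In fact, on every topological manifold with curvature bounded above, the normalized volume defects of small balls converge to a signed Radon measure, the scalar curvature. We give sharp upper and lower bounds for this measure, compute it on the singular set, and express it through Alexandrov's curvature in dimension two. We also determine exactly which pure-dimensional geodesically complete spaces carry such a measure.
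\end{abstract}

\maketitle

\section{Introduction}

An upper curvature bound in the sense of Alexandrov is a one-sided condition, and it does not visibly limit the amount of negative curvature in a space. In dimension two there is nevertheless such a limit. A locally $\CAT(\kappa)$ surface has bounded integral curvature, and so by the theory of Alexandrov--Zalgaller \cite{AZ} its curvature is a signed Radon measure $\omega$. This statement goes back to Alexandrov, and its complete proof is the main theorem of Chowdhury--Hu--Romney--Tsou \cite{CHRT}.

In this paper we remove the restriction on the dimension. A \emph{$\CAT(\kappa)$ manifold} is a locally $\CAT(\kappa)$ length space homeomorphic to a manifold without boundary, of dimension $n\ge2$. We assume no smooth structure, triangulation or Riemannian approximation.

\subsection{Bounded curvature in all dimensions}
The definition of bounded curvature by excesses of non-overlapping triangles is particular to surfaces. We use the substitute introduced by Kapovitch--Lytchak--Petrunin \cite{KLP}. Let $\mu=\HH^n$, let $\beta_n$ be the volume of the Euclidean unit ball, and put
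\[
b_r(x)=\mu(B(x,r)),\qquad
\Scal_r=\frac{6(n+2)}{r^2}\Big(1-\frac{b_r}{\beta_nr^n}\Big)\,\mu .
\]
On a Riemannian manifold, $\Scal_r$ tends to the scalar curvature times the volume as $r\to0$. In the language of \cite{KLP}, a space has \emph{locally finite mm-curvature} if the measures $\Scal_r$ have locally bounded total variation as $r\to0$. Their limit, if there is one, is $6(n+2)$ times the \emph{mm-curvature}. Weak convergence of measures is always tested on compactly supported continuous functions.

\begin{thm}\label{thm:main}
Let $X$ be a $\CAT(\kappa)$ manifold of dimension $n$. Then $X$ has locally finite mm-curvature. Moreover, as $r\to0$ the measures $\Scal_r$ converge weakly to a signed Radon measure $\Scal$, and
\[\Scal\le n(n-1)\kappa\,\mu .\]
\end{thm}

The negative part of $\Scal$ is controlled by volumes at a single scale. For this estimate we take $\kappa\ge0$ and write $\sn t=\sin(\sqrt\kappa\,t)/\sqrt\kappa$, with $\sn t=t$ if $\kappa=0$. Call $r>0$ \emph{admissible} for a compact set $Z$ if $\kappa r^2\le10^{-4}$ and the closed ball $\bar B(p,10r)$ is compact and $\CAT(\kappa)$ for every $p\in Z$. All small $r$ are admissible. Let $Z_r$ denote the closed $r$-neighborhood of $Z$.

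\begin{thm}\label{thm:bound}
Let $X$ be a $\CAT(\kappa)$ manifold with $\kappa\ge0$, and let $r$ be admissible for $Z$. Then
\[
-\Scal(Z)\le\Big(\frac r{\sn r}\Big)^{n+3}\big(n^2\kappa\,\mu(Z_r)-\Scal_r(Z_r)\big).
\]
If $X$ is compact and $r$ is admissible for $X$, then $|\Scal|(X)\le C(n)\,r^{-n-2}\mu(X)^2$.
\end{thm}

For compact $X$ and $\kappa=0$, the first inequality reads
\[
\int_X b_r\,d\mu\ \ge\ \beta_nr^n\Big(\mu(X)-\frac{\Scal(X)}{6(n+2)}\,r^2\Big).
\]
The constant here and the exponent of $\mu(X)$ in the theorem are optimal; see Remark~\ref{rem:sharp}.

\subsection{Singular points and surfaces}
Let $S$ be the set of points whose tangent cone is not $\R^n$, and let $\Theta(p)=\lim_{r\to0}b_r(p)/(\beta_nr^n)\ge1$. Along a face of codimension two in a polyhedral manifold, $2\pi\Theta$ is the total angle.

\begin{thm}\label{thm:singular}
On a $\CAT(\kappa)$ manifold,
\[\Scal|_S=-4\pi\,\Theta(\Theta-1)\,\HH^{n-2}|_S .\]
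In particular, the angle excess $2\pi\Theta-2\pi$ is locally $\HH^{n-2}$-integrable on $S$.
\end{thm}

The next result connects Theorem~\ref{thm:main} with the two-dimensional theory. It is the only one whose proof uses \cite{CHRT} or \cite{AZ}.

\begin{prop}\label{prop:surface}
On a $\CAT(\kappa)$ surface, $\Scal=2\Theta\,\omega=2\omega-\frac1\pi\sum_p\omega(\{p\})^2\delta_p$.
\end{prop}

Thus for $n=2$ the measures $\Scal$ and $\omega$ determine each other. The inequality of Theorem~\ref{thm:main} becomes $\omega\le\kappa\mu$, the measure form of the excess--area inequality in \cite{CHRT}.

\subsection{The bigger picture}
Following Lytchak--Nagano \cite{LN}, a \emph{GCBA space} is a separable, locally compact space with curvature bounded above in which geodesics can be extended locally. It is \emph{purely $n$-dimensional} if every non-empty open subset has dimension $n$. Every $\CAT(\kappa)$ manifold is such a space \cite[II.5.12]{BH}. Within this class we find the exact hypothesis needed for our results.

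\begin{thm}\label{thm:omni}
Let $X$ be a purely $n$-dimensional GCBA space of curvature at most $\kappa$, where $n\ge2$. The following are equivalent.
\begin{enumerate}[label=(\Alph*)]
\item\label{A} $X$ is a topological manifold outside a closed set of zero $\HH^{n-1}$-measure.
\item\label{B} $\Scal_r$ converges weakly to a signed Radon measure as $r\to0$.
\item\label{C} $X$ has locally finite mm-curvature.
\item\label{D} $X$ has vanishing mm-boundary, that is, $r\Scal_r\to0$ weakly.
\end{enumerate}
Under these conditions, the conclusions of Theorems~\ref{thm:main}, \ref{thm:bound} and \ref{thm:singular} hold for $X$.
\end{thm}

Let us compare these statements with earlier work. In dimension two, curvature measures were constructed on polyhedra with curvature bounded above by Burago--Buyalo \cite{BB} and on GCBA spaces by Nagano--Shioya--Yamaguchi \cite{NSY}. Marot \cite{Mar} studies the converse passage from $\omega\le\kappa\mu$ to the $\CAT(\kappa)$ condition. Surfaces of bounded curvature have locally finite mm-curvature by \cite{KLP}, so for $n=2$ the first assertion of Theorem~\ref{thm:main} follows from \cite{CHRT,KLP}. It is also observed in \cite{KLP} that the mm-curvature of a cone is a nonlinear function of its angle.

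In higher dimensions, piecewise smooth pseudomanifolds appear as examples in \cite{KLP}, and Bernig \cite{Ber} treated a different scalar curvature measure on definable $\CAT(\kappa)$ spaces. The closest result to ours is due to Fujioka \cite{Fuj}. By a compactness argument, he bounded the total scalar curvature of a \emph{smooth} manifold with sectional curvature at most $1$ in terms of its dimension, injectivity radius and volume. Theorem~\ref{thm:bound} makes this bound explicit and removes the smoothness assumption. We do not address his conjecture on convergence of curvature tensors. Indeed, by Proposition~\ref{prop:surface} the measure $\Scal$ is not continuous under Gromov--Hausdorff convergence.

For lower curvature bounds, see the integral estimates of Petrunin \cite{Pet} and Li \cite{Li}, the curvature tensor of smoothable spaces of Lebedeva--Petrunin \cite{LP}, and the vanishing theorem for the mm-boundary of Bru\`e--Mondino--Semola \cite{BMS}. The codimension-one branching excluded by \ref{A} also plays a role in the recent work \cite{CMMP} on orientability.

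\subsection{Outline of the paper}
The excess volume of $B(x,r)$ has two sources: the logarithm map at $x$ may decrease volume, and it may fail to be injective. We show that the first contribution, integrated over $x$ and divided by $r^{n+2}$, is almost monotone in $r$. The idea comes from the classical Gelfand--Yaglom formula, which writes the Jacobian of the exponential map as a Fredholm determinant. In nonpositive curvature, every term in the expansion of this determinant is nonnegative.

Sections~\ref{sec:background} and \ref{sec:distance} contain preliminaries. Section~\ref{sec:chains} gives a discrete form of the determinant argument, which needs no curvature tensor. Section~\ref{sec:subsegments} applies it to geodesics, and separately handles those geodesics for which the logarithm map degenerates. Theorems~\ref{thm:main} and \ref{thm:bound} and the equivalences in Theorem~\ref{thm:omni} are proved in Section~\ref{sec:proofs}. The remaining statements are proved in Section~\ref{sec:singular}.

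\section{Background}\label{sec:background}

Throughout, $X$ is a purely $n$-dimensional GCBA space of curvature at most $\kappa$. All constructions take place in small compact $\CAT(\kappa)$ balls. In such a ball, geodesics are unique, local geodesics are minimizing, and geodesics extend until they reach the boundary.

\subsection{Structure of GCBA spaces}
We write $T_p$ for the tangent cone at $p$, and $\log_pq\in T_p$ for the initial velocity of the geodesic from $p$ to $q$ parametrized by $[0,1]$. For admissible $r$, the map $\log_p$ sends $B(p,r)$ onto the $r$-ball about the vertex of $T_p$. Points outside $S$ are \emph{regular}. We use the following results of \cite{LN}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The measure $\mu$ is locally finite. Each $T_p$ is an $n$-dimensional $\CAT(0)$ GCBA space, and $(X,d/r,\mu/r^n,p)$ converges to $(T_p,\HH^n)$ in the pointed measured Gromov--Hausdorff sense as $r\to0$. (Theorems 1.2, 1.4, 1.5 and Sections 5, 12.)
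\item\label{F2} The set of points whose tangent cone has no factor $\R^k$ is a countable union of bi-Lipschitz images of compact subsets of $\R^{k-1}$. In particular $\mu(S)=0$. (Theorem 1.6.)
\item\label{F3} Each regular point has a neighborhood with a bi-Lipschitz chart onto an open subset of $\R^n$ whose coordinates are distance functions. (Theorem 1.3 and Section 1.3.)
\item\label{F4} If $f$ is locally a difference of Lipschitz convex functions, then for almost every $p$ there is a polynomial $P$ of degree at most two on $T_p=\R^n$ with $f(q)=P(\log_pq)+o(d(p,q)^2)$. (Proposition 14.11, which follows Perelman's work on lower curvature bounds.)
\end{enumerate}
These also apply to the purely $2n$-dimensional GCBA space $X\times X$ and its open subsets.

\subsection{Lipschitz maps}\label{sec:lipschitz}
By the first variation formula, the charts in \ref{F3} have linear differentials at regular points, and these are invertible because the charts are bi-Lipschitz. The theorems of Rademacher and Kirchheim \cite{Kir} therefore take the following form. Let $f$ be a locally Lipschitz map from an open subset of $X$ or $X\times X$ to one of these spaces or to $\R^n$. At almost every $z$ there is a seminorm $\md f$ on $T_z$ with
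\[d(f(z'),f(z))=\md f(\log_zz')+o(d(z,z')).\]
At almost every $z$ for which $f(z)$ is regular, there is also a linear map $Df$ with
\[\log_{f(z)}f(z')=Df(\log_zz')+o(d(z,z')).\]
If the dimensions agree, the area formula $\int(g\circ f)\Jac f=\int g(w)\,\#f^{-1}(w)\,dw$ holds for Hausdorff measures and Borel functions $g\ge0$. Here $\Jac f>0$ exactly when $\md f$ is a norm, and $\Jac f=|\det Df|$ when $Df$ exists. In particular, $\Jac f$ vanishes almost everywhere on the preimage of a null set. On $X\times X$ we have $\HH^{2n}=\mu\otimes\mu$.

\section{Preliminaries on the distance function}\label{sec:distance}

\subsection{Comparison estimates}
If $x$ is regular, then $\log_x$ followed by the exponential map of the $n$-dimensional model space of curvature $\kappa$ is $1$-Lipschitz. Hence $b_r(x)$ is at least the volume of the model $r$-ball. Since regular points are dense, this holds for all $x$. Estimating the model volume gives, for any $\kappa\in\R$,
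\begin{equation}\label{eq:gunther}
b_r(x)\ge\beta_nr^n\Big(1-\frac{n(n-1)\kappa}{6(n+2)}r^2\Big),
\qquad \Scal_r\le n(n-1)\kappa\,\mu .
\end{equation}
This is our only use for negative $\kappa$. \emph{From now on $\kappa\ge0$}, and we put $\cs=\sn'$.

For any $p$, the map $\log_p$ is $(r/\sn r)$-Lipschitz on $B(p,r)$. Therefore
\begin{equation}\label{eq:density}
b_r(p)\ge\Theta(p)\,\beta_n\sn^nr .
\end{equation}

Let $\Omega$ be the open set of pairs of distinct points that lie in a common ball $B(p,5r)$, with $r$ admissible for $\{p\}$. For $z=(x,y)\in\Omega$, write $\ell=d(x,y)$ and let $s\mapsto e_s(z)$, $s\in[0,1]$, be the geodesic from $x$ to $y$. The maps $e_s$ are locally Lipschitz. More precisely, moving one endpoint at a time and applying triangle comparison, we obtain as $z'=(x',y')\to z$ that
\begin{equation}\label{eq:jacobi}
d(e_s(z),e_s(z'))\le(1+o(1))\,\frac{\sn((1-s)\ell)\,d(x,x')+\sn(s\ell)\,d(y,y')}{\sn\ell}.
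\end{equation}

\subsection{Second derivatives}
Let $E=d^2/2$ on $\Omega$. This function is locally semiconvex. Indeed, by Reshetnyak's majorization theorem, the distance between points moving along two short geodesics is at most the corresponding distance in a convex model quadrilateral, with equality at both ends, and in the model plane $E$ is smooth. Adding a large multiple of $d(p,x)^2+d(p,y)^2$ thus makes $E$ locally convex, so \ref{F4} applies.

Together with the first variation formula, this shows that almost every $(x,y)\in\Omega$ is \emph{good} in the following sense: $x$ and $y$ are regular, and with $\xi=\log_xx'$ and $\eta=\log_yy'$,
\begin{equation}\label{eq:taylor}
\begin{split}
E(x',y')&=E(x,y)-\ip{\log_xy}{\xi}-\ip{\log_yx}{\eta}+\tfrac12Q(\xi,\eta)+o(|\xi|^2+|\eta|^2),\\
Q(\xi,\eta)&=\ip{\sA\xi}{\xi}-2\ip{\xi}{\sB\eta}+\ip{\sC\eta}{\eta}.
\end{split}
\end{equation}
Here $\sA$ and $\sC$ are symmetric and $\sB\colon T_y\to T_x$ is linear.

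\begin{lemm}\label{lemm:hessian}
At a good pair, $\sB$ is the differential of $\log_x$ at $y$. Moreover,
\[\sA,\sC\ge\frac{\ell\cs\ell}{\sn\ell}\,I,\qquad\|\sB\|\le\frac{\ell}{\sn\ell}.\]
\end{lemm}
\begin{proof}
Convexity of $E(\cdot,y')$ along $[xx']$ and \eqref{eq:taylor} give
\[
-\ip{\log_xy'}{\xi}\le E(x',y')-E(x,y')=-\ip{\log_xy+\sB\eta}{\xi}+O(|\xi|^2)+o(|\eta|^2).
\]
Let $w=\log_xy'-\log_xy-\sB\eta$. If $w\ne0$, choose $x'$ so that $\xi=-\varepsilon|\eta|w/|w|$. Then $|w|\le(O(\varepsilon)+o(1)/\varepsilon)|\eta|$. Since $\varepsilon>0$ is arbitrary, $w=o(|\eta|)$. The bound on $\sB$ now follows from the Lipschitz bound on $\log_x$. The bounds on $\sA$ and $\sC$ follow from hinge comparison, since in the model plane the Hessian of $E(\cdot,y)$ has eigenvalues $1$ and $\ell\cs\ell/\sn\ell\le1$.
\end{proof}

At good pairs define
\[j(x,y)=|\det\sB|,\qquad u(x,y)=\Big(\frac{\sn\ell}{\ell}\Big)^nj(x,y)\in[0,1],\]
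and set $j=u=0$ elsewhere. These functions are measurable, since in charts $\sB$ is a limit of mixed difference quotients of $E$. They are symmetric, since exchanging $x$ and $y$ transposes $\sB$.

\section{Chains of quadratic forms}\label{sec:chains}

This section is pure linear algebra. For $s<t$ let
\[G_{st}(a)=\frac{(a-s)(t-a)}{t-s}\quad\text{for }a\in[s,t],\qquad G_{st}(a)=0\quad\text{otherwise}.\]

\begin{prop}\label{prop:chain}
Let $\Lambda$ be a countable dense subset of $[0,L]$ containing $0$ and $L$, and let $H_t$, $t\in\Lambda$, be Euclidean $n$-spaces. For $s<t$ in $\Lambda$, let
\[F_{st}(\xi,\eta)=\frac{\ip{\sA_{st}\xi}{\xi}-2\ip{\xi}{\sB_{st}\eta}+\ip{\sC_{st}\eta}{\eta}}{t-s}\]
be a quadratic form on $H_s\oplus H_t$ with $\sA_{st},\sC_{st}\ge I$, $\|\sB_{st}\|\le1$ and $\sB_{st}$ invertible. Assume that
\[F_{st}(\xi,\eta)=\min_\zeta\big(F_{sb}(\xi,\zeta)+F_{bt}(\zeta,\eta)\big)\qquad(s<b<t).\]
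Put $D(s,t)=|\det\sB_{st}|^{-1}$. Then there is a nonnegative measure $\nu$ on $(0,L)$ of mass at most $D(0,L)-1$ such that, for all $0<s<t<L$ in $\Lambda$,
\[D(s,t)-1\le\int\frac{G_{st}}{G_{0L}}\,d\nu .\]
\end{prop}

\begin{proof}
Exhaust $\Lambda$ by an increasing sequence of partitions $0=a_0<\dots<a_N=L$. In the first two steps the partition is fixed and $s=a_p<t=a_q$ are nodes.

\emph{1. A determinant formula.} Let $\delta_i=a_i-a_{i-1}$, and let $F_i,\sA_i,\sB_i,\sC_i$ be the data of the interval $[a_{i-1},a_i]$. Using polar decompositions, identify the spaces $H_{a_i}$ with $\R^n$ one after another so that each $\sB_i$ is symmetric with $0<\sB_i\le I$. Put $k_i=\sB_i/\delta_i$. Consider the two forms
\[\sum_{p<i\le q}F_i(\zeta_{i-1},\zeta_i)\qquad\text{and}\qquad\sum_{p<i\le q}\ip{k_i(\zeta_i-\zeta_{i-1})}{\zeta_i-\zeta_{i-1}}.\]
On the subspace $\zeta_p=\zeta_q=0$, the second has a positive definite matrix $\Delta_{st}$. The first has matrix $\Delta_{st}+V$, where $V$ is block diagonal with blocks
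\begin{equation}\label{eq:V}
V_i=\frac{\sC_i-\sB_i}{\delta_i}+\frac{\sA_{i+1}-\sB_{i+1}}{\delta_{i+1}}\ \ge\ \frac{I-\sB_i}{\delta_i}\ \ge\ 0 .
\end{equation}

Minimize the first form over the interior variables from left to right. Eliminating a variable $\zeta$ whose current diagonal block is $M$ replaces the couplings $-2\ip{\xi}{k\zeta}-2\ip{\zeta}{k'\eta}$ by the coupling $-2\ip{\xi}{kM^{-1}k'\eta}$. The product of the determinants of these blocks $M$ is $\det(\Delta_{st}+V)$, and the resulting form is $F_{st}$. The same procedure applies to the second form, whose minimum is $\ip{(\sum k_i^{-1})^{-1}(\zeta_q-\zeta_p)}{\zeta_q-\zeta_p}$. Hence
\[
\frac{|\det\sB_{st}|}{(t-s)^n}=\frac{\prod\det k_i}{\det(\Delta_{st}+V)},\qquad
\frac1{\det\sum k_i^{-1}}=\frac{\prod\det k_i}{\det\Delta_{st}} .
\]
Dividing, we obtain
\begin{equation}\label{eq:det}
D(s,t)=\det\Big(\frac1{t-s}\sum_{p<i\le q}\delta_i\sB_i^{-1}\Big)\,\det(I+\Delta_{st}^{-1}V).
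\end{equation}

\emph{2. Expansion in minors.} Let $\Delta^0_{st}$ be obtained from $\Delta_{st}$ by replacing each $\sB_i$ with $I$. Let $\Gamma_{st}$ be its inverse, extended by zero to all interior nodes of $[0,L]$. The diagonal blocks of $\Gamma_{st}$ are $G_{st}(a_i)I$. Also $0\le\Gamma_{st}\le\Gamma_{0L}$, because $\ip{\Gamma_{st}w}{w}$ is the maximum of $2\ip w\zeta-\ip{\Delta^0_{0L}\zeta}{\zeta}$ over all $\zeta$ supported in $(s,t)$.

Write the full block diagonal matrix $V$ as $WW^T$, with each column of $W$ nonzero and supported at a single node. For any $\Gamma\ge0$,
\[\det(I+\Gamma V)=\det(I+W^T\Gamma W)=1+\sum_{\sigma\ne\emptyset}\det(W^T\Gamma W)_\sigma ,\]
where the sum is over principal minors. This quantity is monotone in $\Gamma$. Since $\Delta_{0L}\le\Delta_{0L}^0$ and $\sB_i^{-1}\ge I$, formula \eqref{eq:det} gives
\begin{equation}\label{eq:mass}
\det(I+\Gamma_{0L}V)\le D(0,L).
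\end{equation}

If $0\le M\le M'$ and $M'_{11}>0$, then $\det M\le(M_{11}/M'_{11})\det M'$, by monotonicity of the Schur complement of the first entry. Let $a(\sigma)$ be the node supporting the first column in $\sigma$. It follows that
\[\det(W^T\Gamma_{st}W)_\sigma\le\frac{G_{st}(a(\sigma))}{G_{0L}(a(\sigma))}\det(W^T\Gamma_{0L}W)_\sigma .\]
Let $\nu_N$ be the sum over $\sigma\neq\emptyset$ of point masses of weight $\det(W^T\Gamma_{0L}W)_\sigma$ at $a(\sigma)$. This measure is independent of $s,t$, has mass at most $D(0,L)-1$, and satisfies
\begin{equation}\label{eq:nuN}
\det(I+\Gamma_{st}V)\le1+\int\frac{G_{st}}{G_{0L}}\,d\nu_N .
\end{equation}

\emph{3. Refining the partition.} Pass to a subsequence along which $\nu_N$ converges weakly on $(0,L)$ to a measure $\nu$. Fix $0<s<t<L$ in $\Lambda$. Keeping only the minors of size one in \eqref{eq:mass} gives $G_{0L}(a_i)\tr V_i\le D(0,L)-1$. By \eqref{eq:V},
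\[\|I-\sB_i\|\le\delta_i\,\frac{D(0,L)-1}{G_{0L}(a_i)}\le\varepsilon_N\qquad\text{for }s<a_i\le t,\]
where $\varepsilon_N\to0$. Put $c=(1-\varepsilon_N)^{-1}$. Then $\sB_i^{-1}\le cI$ for these $i$, and $\Delta_{st}^{-1}\le c\,\Gamma_{st}$. Apply the inequality $1+cx\le(1+x)^c$ to the eigenvalues of $W^T\Gamma_{st}W$. With \eqref{eq:det} and \eqref{eq:nuN}, this yields
\[D(s,t)\le c^n\Big(1+\int\frac{G_{st}}{G_{0L}}\,d\nu_N\Big)^{c}.\]
The integrand is continuous with compact support in $(0,L)$, so the claim follows as $N\to\infty$.
\end{proof}

\section{Subdividing geodesics}\label{sec:subsegments}

For $0\le s<t\le1$, let $\pi_{st}=(e_s,e_t)\colon\Omega\to\Omega$ be the map passing from a geodesic to a subsegment, and let $J_{st}=\Jac\pi_{st}$. The following is our main estimate.

\begin{prop}\label{prop:key}
For almost every $z\in\Omega$ there is a nonnegative measure $\nu_z$ on $(0,1)$ of mass at most $1-u(z)$ such that, for all rational $0<s<t<1$,
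\[J_{st}(z)\big(1-u(\pi_{st}z)\big)\le\Big(\frac\ell{\sn\ell}\Big)^{n+3}(t-s)^n\int\frac{G_{st}}{G_{01}}\,d\nu_z .\]
\end{prop}

\subsection{Variations of a generic geodesic}
In this section $s,b,t$ are rational numbers in $[0,1]$. By Section~\ref{sec:lipschitz}, almost every $z$ has the following properties, and we fix such a $z$.
\begin{itemize}
\item The pair $z$ is good, and each $e_s$ has a metric differential at $z$, a seminorm $|\cdot|_s$ on $T_z$.
\item If $\gamma_s=e_s(z)$ is regular, then $e_s$ has a differential $Y_s\colon T_z\to T_{\gamma_s}$. Thus $|v|_s=|Y_sv|$.
\item If $s<t$ and $|\cdot|_s+|\cdot|_t$ is a norm, then $(\gamma_s,\gamma_t)$ is good.
\end{itemize}
In the last case we call the interval $[s,t]$ \emph{nondegenerate}. Then $J_{st}=|\det(Y_s,Y_t)|>0$, and we write $Q_{st},\sA_{st},\sB_{st},\sC_{st},j_{st},u_{st}$ for the data of the pair $(\gamma_s,\gamma_t)$. For a degenerate interval, $J_{st}=0$. Note that $J_{01}=1$.

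Applying \eqref{eq:jacobi} to a subsegment gives
\begin{equation}\label{eq:convex}
|v|_b\le\frac{\sn((t-b)\ell)\,|v|_s+\sn((b-s)\ell)\,|v|_t}{\sn((t-s)\ell)}\qquad(s<b<t).
\end{equation}
Hence an interval containing a nondegenerate interval is nondegenerate. If $[s,b]\subset[s,t]$ are nondegenerate, then $(Y_s,Y_b)(Y_s,Y_t)^{-1}$ is block triangular, and so
\begin{equation}\label{eq:ratio}
J_{sb}/J_{st}=\big|\det\big(Y_b\circ(Y_t|_{\ker Y_s})^{-1}\big)\big| .
\end{equation}
Each statement in this subsection has a mirror version, obtained by reversing the geodesic.

\begin{lemm}\label{lemm:subdivide}
Let $s<b<t$.
\begin{enumerate}[label=(\roman*)]
\item If $[s,b]$ and $[b,t]$ are nondegenerate, then
\[\frac{Q_{st}(\xi,\eta)}{t-s}=\min_\zeta\Big(\frac{Q_{sb}(\xi,\zeta)}{b-s}+\frac{Q_{bt}(\zeta,\eta)}{t-b}\Big).\]
\item If $j(z)>0$, then every interval $[s,t]$ is nondegenerate and $J_{st}\,j_{st}=(t-s)^nj(z)$.
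\item If $[0,b]$ and $[b,1]$ are nondegenerate, then $j(z)>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) For $x',m,y'$ near $\gamma_s,\gamma_b,\gamma_t$ we have
\[\frac{E(x',y')}{t-s}\le\frac{E(x',m)}{b-s}+\frac{E(m,y')}{t-b},\]
with equality when $m$ divides $[x'y']$ in the ratio $(b-s):(t-b)$. Take points with logarithms $\varepsilon\xi,\varepsilon\zeta,\varepsilon\eta$ and insert \eqref{eq:taylor}. The constant and linear terms cancel, which proves ``$\le$''. If instead $m$ is the division point, then $\varepsilon^{-1}\log_{\gamma_b}m$ stays bounded as $\varepsilon\to0$, and each of its limit points $\zeta$ gives equality. This proves (i). For $[s,t]=[0,1]$, it also shows that $Y_b(\xi,\eta)$ is a minimizer. Therefore
\begin{equation}\label{eq:minimizer}
\Big(\frac{\sC_{0b}}b+\frac{\sA_{b1}}{1-b}\Big)Y_b(\xi,\eta)=\frac{\sB_{0b}^T\xi}b+\frac{\sB_{b1}\eta}{1-b},
\end{equation}
and the matrix on the left is positive definite by Lemma~\ref{lemm:hessian}.

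(ii) Suppose first only that $[s,t]$ is nondegenerate, and put $\lambda=(b-s)/(t-s)$. Let $v\in\ker Y_s$ and choose $z'$ with $\log_zz'=\varepsilon v$. Then $d(e_s(z'),\gamma_s)=o(\varepsilon)$, so $e_b(z')$ is within $o(\varepsilon)$ of $e_\lambda(\gamma_s,e_t(z'))$. The logarithm of the latter point at $\gamma_s$ is $\lambda\log_{\gamma_s}e_t(z')$. By Lemma~\ref{lemm:hessian},
\[\log_{\gamma_s}e_b(z')-\log_{\gamma_s}\gamma_b=\varepsilon\lambda\,\sB_{st}Y_tv+o(\varepsilon).\]
Thus $|v|_b=0$ implies $\sB_{st}Y_tv=0$. So if $j_{st}>0$, then $[s,b]$ is nondegenerate. Furthermore, whenever $[s,b]$ is nondegenerate, the same expansion gives
\begin{equation}\label{eq:chainrule}
\sB_{sb}Y_b=\lambda\,\sB_{st}Y_t\quad\text{on }\ker Y_s .
\end{equation}
By \eqref{eq:ratio}, $J_{sb}j_{sb}=\lambda^nJ_{st}j_{st}$. To prove (ii), use these facts to pass from $[0,1]$ to $[0,t]$, and their mirror versions to pass from $[0,t]$ to $[s,t]$.

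(iii) Since $[b,1]$ is nondegenerate, $Y_b(\cdot,0)$ is injective. By \eqref{eq:minimizer}, $\sB_{0b}$ is invertible. Since $[0,b]$ is nondegenerate, $Y_b(0,\cdot)$ is injective. By \eqref{eq:chainrule}, $b\,\sB_{01}=\sB_{0b}Y_b(0,\cdot)$ is invertible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Fix $0<s<t<1$ and put $\delta=(t-s)\ell$. Define
\[R_{st}(a)=\frac{\sn((a-s)\ell)\,\sn((t-a)\ell)}{\sn\delta}\cdot\frac{\sn\ell}{\sn(a\ell)\,\sn((1-a)\ell)}\]
for $a\in[s,t]$, and $R_{st}(a)=0$ otherwise. For $\lambda\in[0,1]$ we have $\lambda\sn\ell\le\sn(\lambda\ell)\le\lambda\ell$, so $R_{st}\le(\ell/\sn\ell)^3G_{st}/G_{01}$. It therefore suffices to find $\nu_z$, independent of $s$ and $t$, such that
\begin{equation}\label{eq:goal}
J_{st}\big(1-u(\pi_{st}z)\big)\le\Big(\frac{\sn\delta}{\sn\ell}\Big)^n\int R_{st}\,d\nu_z .
\end{equation}

\emph{Case 1: $j(z)>0$.} All intervals are nondegenerate. Put $c_s=\cs(s\ell)$ and $\tau_s=\sn(s\ell)/c_s$. For all rational $0\le s<t\le1$, define
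\[F_{\tau_s\tau_t}(\xi,\eta)=\frac{Q_{st}(c_s\xi,c_t\eta)}{(t-s)\ell}-\kappa\tau_sc_s^2|\xi|^2+\kappa\tau_tc_t^2|\eta|^2 .\]
The addition formulas give
\[\frac1{\tau_t-\tau_s}=\frac{c_sc_t}{\sn\delta}=c_s^2\Big(\frac{\cs\delta}{\sn\delta}-\kappa\tau_s\Big)=c_t^2\Big(\frac{\cs\delta}{\sn\delta}+\kappa\tau_t\Big).\]
By Lemma~\ref{lemm:hessian}, these forms satisfy the bounds required in Proposition~\ref{prop:chain}, with mixed block $(\sn\delta/\delta)\sB_{st}$. This block is invertible by Lemma~\ref{lemm:subdivide}(ii). The minimum property follows from Lemma~\ref{lemm:subdivide}(i), since the added terms cancel at the middle point. We have $D(\tau_s,\tau_t)=1/u_{st}$ and $G_{\tau_s\tau_t}(\tau_a)/G_{0\tau_1}(\tau_a)=R_{st}(a)$. After a change of variable, Proposition~\ref{prop:chain} gives a measure $\nu$ on $(0,1)$ of mass at most $1/u(z)-1$ with
\[1/u_{st}-1\le\int R_{st}\,d\nu .\]
Lemma~\ref{lemm:subdivide}(ii) says that $J_{st}u_{st}=(\sn\delta/\sn\ell)^nu(z)$. Multiplying these two relations gives \eqref{eq:goal} with $\nu_z=u(z)\nu$.

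\emph{Case 2: $j(z)=0$.} This case can occur on a set of positive measure, as it does for geodesics through the vertex of a two-dimensional cone. Let $a$ be the supremum of $0$ and all $b\in(0,1)$ for which $[0,b]$ is degenerate. Then $[0,b]$ is degenerate for $0<b<a$. By Lemma~\ref{lemm:subdivide}(iii), $[b,1]$ is degenerate for $a<b<1$. Thus every nondegenerate interval contains $a$. Let $\nu_z$ be the unit mass at $a$ if $0<a<1$, and zero otherwise.

To check \eqref{eq:goal}, we may assume that $[s,t]$ is nondegenerate, so that $s\le a\le t$. By \eqref{eq:convex}, the map $Y_t\circ(Y_1|_{\ker Y_0})^{-1}$ has norm at most $\sn(t\ell)/\sn\ell$. For $0<b<a$ there is $v\ne0$ with $|v|_0=|v|_b=0$. Applying \eqref{eq:convex} on $[b,1]$ to this vector shows that the least singular value of the map is at most $\sn((t-b)\ell)/\sn((1-b)\ell)$. Letting $b\uparrow a$ and using \eqref{eq:ratio}, we get
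\[J_{0t}\le\Big(\frac{\sn(t\ell)}{\sn\ell}\Big)^{n-1}\frac{\sn((t-a)\ell)}{\sn((1-a)\ell)} .\]
In particular $t>a$. For $a<b<t$ there is $v\ne0$ with $|v|_b=|v|_t=0$. The mirror argument, applied to $Y_s\circ(Y_0|_{\ker Y_t})^{-1}$, gives
\[\frac{J_{st}}{J_{0t}}\le\Big(\frac{\sn\delta}{\sn(t\ell)}\Big)^{n-1}\frac{\sn((a-s)\ell)}{\sn(a\ell)} .\]
The product of these inequalities is $J_{st}\le(\sn\delta/\sn\ell)^nR_{st}(a)$, which implies \eqref{eq:goal}. \qed

\section{$\CAT(\kappa)$ manifolds have bounded curvature}\label{sec:proofs}

\subsection{Almost monotonicity}
Define nonnegative measures $K_r$ on $X$ by
\[K_r(\varphi)=\frac{6(n+2)}{\beta_nr^{n+2}}\iint_{d(x,y)<r}\varphi(x)\big(1-u(x,y)\big)\,d\mu(y)\,d\mu(x),\]
and put $\varphi^r(x)=\sup_{B(x,r)}\varphi$. Condition \ref{A} is not needed in this subsection.

\begin{prop}\label{prop:monotone}
Let $r$ be admissible for $Z$, and let $\varphi\ge0$ be a bounded Borel function vanishing outside $Z_r$. Then for all $0<\lambda<1$,
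\[K_{\lambda r}(\varphi)\le(1-\lambda)^{-3}\Big(\frac r{\sn r}\Big)^{n+3}K_r(\varphi^r).\]
\end{prop}

\begin{proof}
By monotone convergence we may assume that $\lambda$ is rational. Let $s\in(0,1-\lambda)$ be rational. Since geodesics extend, every pair $(x',y')$ with $x'\in Z_r$ and $0<d(x',y')<\lambda r$ equals $\pi_{s,s+\lambda}(x,y)$ for some $(x,y)\in\Omega$ with $d(x,y)<r$. Also $\varphi(x')\le\varphi^r(x)$. The area formula gives
\begin{equation}\label{eq:area}
\iint_{d<\lambda r}\varphi(x')(1-u)\ \le\ \iint_{d<r}\varphi^r(x)\,J_{s,s+\lambda}\,(1-u\circ\pi_{s,s+\lambda}).
\end{equation}

Let $h=(1-\lambda)/N$. For $0<k<N$ put $s_k=kh$ and $p_k=hs_k(1-\lambda-s_k)$. Then $\sum p_k\to(1-\lambda)^3/6$ as $N\to\infty$. If $a\in[s,s+\lambda]$, then $s(1-\lambda-s)\le a(1-a)=G_{01}(a)$. The function $s\mapsto G_{s,s+\lambda}(a)$ is $1$-Lipschitz and has integral $\lambda^2/6$ over $\R$. Hence, uniformly in $a\in(0,1)$,
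\[\sum_kp_k\frac{G_{s_k,s_k+\lambda}(a)}{G_{01}(a)}\le h\sum_kG_{s_k,s_k+\lambda}(a)\le\frac{\lambda^2}6+O(h).\]
By Proposition~\ref{prop:key}, at almost every pair under consideration we have
\[\sum_kp_kJ_{s_k,s_k+\lambda}(1-u\circ\pi_{s_k,s_k+\lambda})\le\Big(\frac r{\sn r}\Big)^{n+3}\lambda^n\Big(\frac{\lambda^2}6+O(h)\Big)(1-u).\]
Now sum \eqref{eq:area} over $s=s_k$ with weights $p_k$, and let $N\to\infty$.
\end{proof}

\begin{cor}\label{cor:limit}
As $r\to0$, the measures $K_r$ converge weakly to a Radon measure $K$. If $r$ is admissible for $Z$, then
\begin{equation}\label{eq:Kbound}
K(Z)\le(r/\sn r)^{n+3}K_r(Z_r).
\end{equation}
\end{cor}

\begin{proof}
Let $\varphi\ge0$ be continuous with compact support. Letting $\lambda\to0$ in Proposition~\ref{prop:monotone} gives, for all small $r$,
\begin{equation}\label{eq:limsup}
\limsup_{\rho\to0}K_\rho(\varphi)\le(r/\sn r)^{n+3}K_r(\varphi^r)<\infty .
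\end{equation}
So the measures $K_\rho$ are locally bounded as $\rho\to0$. As $r\to0$, the functions $\varphi^r$ converge uniformly to $\varphi$, with supports in a fixed compact set. Hence $K_r(\varphi^r)-K_r(\varphi)\to0$, and \eqref{eq:limsup} yields $\limsup K_\rho(\varphi)\le\liminf K_r(\varphi)$. This proves convergence. For \eqref{eq:Kbound}, apply \eqref{eq:limsup} to $\varphi=(1-d(\cdot,Z)/\varepsilon)_+$ and let $\varepsilon\to0$.
\end{proof}

\subsection{Branching of geodesics}
The topological hypothesis enters through the next lemma. The duality argument in its proof is akin to P.~Thurston's treatment of geodesic contractions in $\CAT(0)$ manifolds \cite{Thu}.

\begin{lemm}\label{lemm:injective}
Assume \ref{A}. Let $r$ be admissible for $Z$ and let $x\in Z_r$ be regular. Then almost every $v\in T_x$ with $|v|<r$ has exactly one preimage under $\log_x$.
\end{lemm}

\begin{proof}
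The map $y\mapsto\log_xy/d(x,y)$ is locally Lipschitz on $B(x,r)\setminus\{x\}$. It therefore sends the exceptional set in \ref{A} to a null subset of the unit sphere. So for almost every $v$, all geodesics of length less than $r$ from $x$ in the direction of $v$ consist of manifold points. By the area formula, almost every $v$ also has only finitely many preimages $y_1,\dots,y_m$, and $m\ge1$. Fix $v\neq0$ with both properties and suppose that $m\ge2$.

Let $p$ be the last common point of $[xy_1]$ and $[xy_2]$. Choose $0<\varepsilon<|v|-d(x,p)$ so small that $U=B(p,\varepsilon)$ is a manifold, and that any two of the geodesics $[xy_i]$ through $p$ either separate at $p$ or agree in $U$. Choose $x'\in U\setminus\{p\}$ on $[xp]$ if $p\ne x$, and on a geodesic with direction $-v$ if $p=x$. Consider the relatively closed set
\[\mathcal W=\{y\in U:p\in[x'y]\}.\]
For $y\in\mathcal W\setminus\{p\}$, the geodesic $[xy]$ passes through $p$ and has the direction of $v$, so it extends to one of the $[xy_i]$. Conversely, the points of $U$ lying beyond $p$ on these geodesics belong to $\mathcal W$. Thus $\mathcal W$ consists of $k\ge2$ half-open arcs joined at $p$, and $H^1_c(\mathcal W;\mathbb Z_2)=\mathbb Z_2^{k-1}\ne0$.

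On the other hand, both $U$ and $U\setminus\mathcal W$ contract to $x'$ along geodesics. Alexander duality in the manifold $U$ \cite[Section 6.9]{Spa} gives
\[H^1_c(\mathcal W;\mathbb Z_2)\cong H_{n-1}(U,U\setminus\mathcal W;\mathbb Z_2)=0,\]
a contradiction.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main}, \ref{thm:bound} and \ref{thm:omni}}
Assume \ref{A}, which holds for manifolds. For almost every $x$, the pair $(x,y)$ is good for almost every nearby $y$. By Lemmas~\ref{lemm:hessian} and \ref{lemm:injective} and the area formula,
\[\int_{B(x,r)}u(x,y)\,d\mu(y)=\int_{|v|<r}\Big(\frac{\sn|v|}{|v|}\Big)^ndv=\beta_nr^n\Big(1-\frac{c(r)\,r^2}{6(n+2)}\Big),\]
where $0\le c(r)\le n^2\kappa$ and $c(r)\to n^2\kappa$ as $r\to0$. Hence, on $Z_r$ for admissible $r$,
\begin{equation}\label{eq:split}
\Scal_r=c(r)\mu-K_r .
\end{equation}
By Corollary~\ref{cor:limit}, the measures $\Scal_r$ are locally bounded and converge to $\Scal=n^2\kappa\mu-K$. With \eqref{eq:gunther}, this proves Theorem~\ref{thm:main} and the implication \ref{A}$\Rightarrow$\ref{B}.

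The first part of Theorem~\ref{thm:bound} follows from \eqref{eq:Kbound} and \eqref{eq:split}. For the second, use $|\Scal|\le n^2\kappa\mu+K$. By definition $K_r(X)\le C(n)r^{-n-2}\mu(X)^2$. The same bound holds for $\kappa\mu(X)$, since $\kappa\le r^{-2}$ and $r^n\le C(n)\mu(X)$ by volume comparison.

The implication \ref{B}$\Rightarrow$\ref{C} follows from the one-sided bound \eqref{eq:gunther}, and \ref{C}$\Rightarrow$\ref{D} is immediate.

It remains to prove \ref{D}$\Rightarrow$\ref{A}. Let $P$ be the set of singular points whose tangent cone has a factor $\R^{n-1}$. The other factor is then a union of at least three rays, so $\Theta\ge3/2$ on $P$. Suppose that $\HH^{n-1}(P\cap Z)>0$ for some compact $Z$. By \eqref{eq:density} there is $\varepsilon=\varepsilon(n)>0$ such that, for small $r$,
\[b_r(x)\ge b_{(1-\varepsilon)r}(q)\ge\tfrac54\beta_nr^n\qquad\text{whenever }q\in P\cap Z,\ x\in B(q,\varepsilon r).\]
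A maximal $2\varepsilon r$-separated subset of $P\cap Z$ has at least $c_1r^{1-n}$ points, with $c_1>0$ independent of small $r$. The $\varepsilon r$-balls about these points are disjoint, and their union has measure at least $c_2r$. On this union the density of $\Scal_r$ is at most $-r^{-2}$, and elsewhere it is at most $n(n-1)\kappa$. If $\varphi\ge0$ is a test function equal to $1$ near $Z$, then $r\Scal_r(\varphi)\le-c_2+O(r)$, contradicting \ref{D}.

Thus $\HH^{n-1}(P)=0$, and \ref{F2} gives $\HH^{n-1}(S)=0$. The set of non-manifold points is closed, and it lies in $S$ by \ref{F3}. This proves \ref{A}. The assertion of Theorem~\ref{thm:omni} concerning Theorem~\ref{thm:singular} is proved next. \qed

\section{Curvature of the singular set}\label{sec:singular}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
We assume only \ref{A}. Put $f=4\pi\Theta(\Theta-1)$. Since $\mu(S)=0$, we must show that $K|_S=f\,\HH^{n-2}|_S$.

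\emph{1. Tangent cones.} Let $T=T_p$ have vertex $o$, and let $K^T_\lambda$ denote the measure $-\Scal_\lambda$ of $T$. By \ref{F1} and \eqref{eq:split}, for all $\lambda,M>0$,
\begin{equation}\label{eq:blowup}
\lim_{r\to0}r^{2-n}K_{\lambda r}(B(p,Mr))=K^T_\lambda(B(o,M)).
\end{equation}
Here we use that the sets $\{d(o,\cdot)=M\}\subset T$ and $\{d=\lambda\}\subset T\times T$ are null, which follows by scaling. Proposition~\ref{prop:monotone} now gives
\[0\le K^T_\lambda(B(o,M))\le8K^T_1(B(o,M+1))\qquad(\lambda\le1/2).\]
The cone $T$ inherits the lower volume bound \eqref{eq:gunther}, so it is purely $n$-dimensional. We have shown that it satisfies \ref{C}, and hence \ref{A}.

In particular, no singular tangent cone has a factor $\R^{n-1}$. By \ref{F2}, the set $S$ is countably $(n-2)$-rectifiable, and at $\HH^{n-2}$-almost every $p\in S$ we have $T_p=\R^{n-2}\times C(\Sigma)$. Here $\Sigma$ is a compact, purely one-dimensional, geodesically complete $\CAT(1)$ space, and so a finite graph without endpoints. Condition \ref{A} for $T_p$ excludes branch points. Thus $\Sigma$ is a union of circles, each of length at least $2\pi$, with total length $\theta=2\pi\Theta(p)$.

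In $C(\Sigma)$, a ball of radius $\rho$ centered at distance $a$ from the vertex has area
\[\pi\rho^2+\tfrac12(\theta-2\pi)(\rho-a)_+^2 .\]
The integral of the second term over all centers is $\theta(\theta-2\pi)\rho^4/24$. It follows that $K_1^T$ is the product of Lebesgue measure on $\R^{n-2}$ with a measure supported in the closed unit ball of $C(\Sigma)$, of mass
\[\frac{6(n+2)}{\beta_n}\cdot\frac{\theta(\theta-2\pi)}{24}\int_{\R^{n-2}}(1-|w|^2)_+^2\,dw=\frac{\theta(\theta-2\pi)}\pi=f(p).\]
We used that the integral equals $4\beta_n/(\pi(n+2))$. Therefore, at these points and for $M>1$,
\begin{equation}\label{eq:twosided}
\Big(1-\frac1M\Big)^{n-2}f(p)\le\lim_{r\to0}\frac{K_r(B(p,Mr))}{\beta_{n-2}(Mr)^{n-2}}\le f(p).
\end{equation}

\emph{2. The upper bound.} By \eqref{eq:Kbound}, $K(\bar B(p,Mr))\le(1+o(1))K_r(B(p,(M+2)r))$. So the upper density
\[\limsup_{\rho\to0}\frac{K(\bar B(p,\rho))}{\beta_{n-2}\rho^{n-2}}\]
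is finite everywhere by \eqref{eq:blowup}. Consequently $K$ vanishes on $\HH^{n-2}$-null sets. Letting $M\to\infty$ in \eqref{eq:twosided} shows that this density is at most $f(p)$ almost everywhere on $S$. A rectifiable set of finite Hausdorff measure has density one almost everywhere \cite{Kir}. Differentiating $K$ on each bi-Lipschitz piece of $S$ therefore gives $K|_S\le f\,\HH^{n-2}|_S$.

\emph{3. The lower bound.} Fix $\varepsilon>0$. By \cite{Kir}, up to a null set $S$ is a countable disjoint union of compact sets that embed in $(n-2)$-dimensional normed spaces with bi-Lipschitz constants as close to $1$ as we wish. Let $P$ be any compact subset of one of these pieces, and put $m=\HH^{n-2}|_P$. By the isodiametric inequality in normed spaces, we may arrange that $m(B(x,\rho))\le(1+\varepsilon)\beta_{n-2}\rho^{n-2}$ for all $x\in X$ and $\rho>0$. Then \eqref{eq:twosided}, Fatou's lemma and Fubini's theorem give
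\begin{align*}
\Big(1-\frac1M\Big)^{n-2}\int f\,dm
&\le\liminf_{r\to0}\int\frac{m(B(x,Mr))}{\beta_{n-2}(Mr)^{n-2}}\,dK_r(x)\\
&\le(1+\varepsilon)\limsup_{r\to0}K_r(P_{Mr})\le(1+\varepsilon)K(P).
\end{align*}
Let $M\to\infty$. By inner regularity, $f\,\HH^{n-2}|_S\le(1+\varepsilon)K|_S$. Finally let $\varepsilon\to0$.
\end{proof}

\begin{rem}\label{rem:sharp}
For odd $N\ge3$, glue $N$ unit squares by translations into a closed surface with a single vertex, of angle $2\pi N$. Let $X$ be its product with the torus $\R^{n-2}/\mathbb Z^{n-2}$. This is a $\CAT(0)$ manifold whose closed geodesics have length at least $1$, so it has an admissible radius independent of $N$. Its volume is $N$. The computation in Step 1 gives $\Scal_r(X)=\Scal(X)=-4\pi N(N-1)$ for small $r$. Thus equality holds in the first inequality of Theorem~\ref{thm:bound}, and the exponent of $\mu(X)$ in the second cannot be lowered. Equality holds in Theorem~\ref{thm:main} for constant curvature $\kappa$.
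\end{rem}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
Fix $p\in X$. We first show that, for all $x$ near $p$ and all $r$ below a fixed bound,
\begin{equation}\label{eq:GB}
b_r(x)=\pi r^2-\frac12\int(r-d(x,y))_+^2\,d\omega(y).
\end{equation}
On a smooth surface this holds up to the injectivity radius, by integrating twice the Gauss--Bonnet identity $\partial_r^2b_r(x)=2\pi-\omega(B(x,r))$.

Choose a closed disk neighborhood $D$ of $p$ with $\kappa\mu(D)<\pi$, and an admissible $r_0$ with $\bar B(p,10r_0)$ in the interior of $D$. By \cite[Theorem 1.4]{CHRT}, the metric $d$ is a uniform limit of smooth metrics $d_k$ of curvature at most $\kappa$ whose areas satisfy $\limsup\mu_k(D)\le\mu(D)$. For large $k$, the injectivity radius of $d_k$ is at least $r_0$ on $B(p,r_0)$. Otherwise Klingenberg's lemma would give a simple geodesic loop in $D$. This loop would bound a disk in $D$ of total curvature at least $\pi$, contrary to $\kappa\mu_k(D)<\pi$.

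So \eqref{eq:GB} holds for $d_k$ and its curvature measure $\omega_k$. Since $\omega_k\le\kappa\mu_k$, the case $x=p$, $r=r_0$ bounds $|\omega_k|(B(p,r_0/2))$ uniformly in $k$. Under uniform convergence with such a bound, curvature and area converge weakly \cite[Chapters VII and VIII]{AZ}, and the limiting area is $\mu$ by \cite[Proposition 1.3]{CHRT}. Passing to the limit gives \eqref{eq:GB} for all but countably many small $r$, and then for all small $r$ by monotonicity.

Formula \eqref{eq:GB} shows that $b_r/r^2$ is locally bounded and that $\Theta(y)=1-\omega(\{y\})/(2\pi)$. Moreover,
\[\frac1{r^4}\int(r-d(x,y))_+^2\,d\mu(x)=\frac2{r^4}\int_0^r(r-\rho)\,b_\rho(y)\,d\rho\longrightarrow\frac\pi6\,\Theta(y)\]
locally boundedly in $y$. For a test function $\varphi$, dominated convergence now gives
\[\Scal_r(\varphi)=\frac{12}{\pi r^4}\iint\varphi(x)(r-d(x,y))_+^2\,d\mu(x)\,d\omega(y)\longrightarrow2\int\varphi\,\Theta\,d\omega .\qedhere\]
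\end{proof}

\end{document}
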